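\documentclass{article}
\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newcommand{\RR}{\mathbb{R}}
\DeclareMathOperator{\conv}{Conv}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title{The cost of fixing a hole}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a convex $n$-gon with at most $n$ points in its interior always spans an empty convex polygon, or hole, with $\Omega(\alpha(n))$ vertices, where $\alpha$ is the inverse Ackermann function, and that this is best possible. More generally, for large $\ell$, the smallest planar set which has no $\ell$-hole and contains $n$ points in convex position has size $n\alpha_{\Theta(\ell)}(n)$ up to a constant factor, where $\alpha_k$ is the $k$-th function in the inverse Ackermann hierarchy. This is the least possible cost of fixing a large hole in the sense of Conlon and Lim. It also follows that every discrete planar set with finite Helly number has sublinear quantitative Helly numbers.
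\end{abstract}

\section{Introduction}

A finite set in the plane is in \emph{general position} if no three of its points are collinear and in \emph{convex position} if each of its points is a vertex of its convex hull. An \emph{$\ell$-hole} in a set $P\subset\RR^2$ is a set of $\ell$ points of $P$ in convex position whose convex hull contains no other point of $P$. Large sets in general position have large subsets in convex position~\cite{ESz35}, and Erd\H{o}s~\cite{E78} asked whether they also have large holes. They do have $5$-holes~\cite{H78} and $6$-holes~\cite{G08,N07}, but Horton~\cite{H83} built arbitrarily large sets with no $7$-hole. Conlon and Lim~\cite{CL} went further, proving that any holes a set starts with can be fixed: every finite planar set in general position has a superset in general position with no $9$-hole, and a similar statement holds in every dimension.

The first example they have in mind is a set which is itself one large hole, that is, the vertex set of a convex $n$-gon. How many points does it take to fix it? The argument in~\cite{CL} overlays a sufficiently fine perturbed lattice, so the number of points it uses depends on the coordinates. Destroying the original holes is cheap, since $n-2$ points suffice to pierce every triangle~\cite{KM88}. The difficulty is that the new points form holes of their own.

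The standard sets without large holes suggest that the cost should be considerable. A Horton set of size $N$ has only $O(\log N)$ points in convex position, while Valtr's perturbed lattice~\cite{V92} has $O(N^{1/3})$. On the other hand, to our knowledge it was not known that a linear number of points can never suffice. A convex $n$-gon with $m$ interior points easily yields a hole of size $\Omega(n/(m+1))$, which is of no use once $m$ is comparable to $n$. Valtr~\cite{V02}, extending a result of K\'arolyi, Pach and T\'oth~\cite{KPT01}, found large holes under the much stronger assumption that every triangle contains a bounded number of points (see also~\cite{KL03}). Our main result says that a linear number of points never suffices, but that it fails by the narrowest of margins.

\begin{thm}\label{thm:main}
Fix $\varepsilon>0$. Let $g_\varepsilon(n)$ be the largest $\ell$ such that every set in general position consisting of the vertices of a convex $n$-gon and at most $\varepsilon n$ interior points has an $\ell$-hole. Then
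\[ g_\varepsilon(n)=\Theta(\alpha(n)). \]
\end{thm}

Here $\alpha$ is the inverse Ackermann function, defined as follows. Let $A_1(x)=2x$ and, for $k\geq 2$, let
\[ A_k(0)=1,\qquad A_k(x)=A_{k-1}(A_k(x-1)). \]
Thus $A_2(x)=2^x$ and $A_3$ is the tower function. For $x\geq 1$, the value $A_k(x)$ is increasing in $x$ and non-decreasing in $k$. We set
\[ \alpha_k(n)=\min\{x\geq 0: A_k(x)\geq n\},\qquad \alpha(n)=\min\{k:\alpha_k(n)\leq 3\}, \]
so that $\alpha_2(n)=\lceil\log_2 n\rceil$ and $\alpha_3(n)=\log^* n$.

Theorem~\ref{thm:main} comes from a pair of more precise results, which describe the whole trade-off between the number of points added and the size of the holes that remain. The first applies to every convex polygon and does not need general position.

\begin{thm}\label{thm:lower}
Let $\ell,n\geq 3$. If a finite set $P\subset\RR^2$ contains $n$ points in convex position and has no $\ell$-hole, then
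\[ |P|\geq \tfrac16\, n\,\alpha_{4\ell+2}(n). \]
\end{thm}

\begin{thm}\label{thm:upper}
For any $k\geq1$ and $n\geq 3$, there is a set $P\subset\RR^2$ in general position with no $300k$-hole such that $\conv P$ has $n$ vertices and
\[ |P|\leq 20\,n\,\alpha_k(n). \]
\end{thm}

For instance, there are sets with $n$ hull vertices, $O(n\log^* n)$ points in total and only holes of bounded size. We have made no attempt to optimise the constants. Before going further, we check that these two results imply the first.

\begin{proof}[Proof of Theorem~\ref{thm:main} given Theorems~\ref{thm:lower} and~\ref{thm:upper}]
Suppose that a set as in Theorem~\ref{thm:main} has no $\ell$-hole and let $x=\lceil 6(1+\varepsilon)\rceil$. By Theorem~\ref{thm:lower}, $n\leq A_{4\ell+2}(x)$. For $u\geq3$, we have
\[ A_{k+1}(u)=A_k(A_{k+1}(u-1))\geq A_k(2^{u-1})\geq A_k(u+1). \]
Hence $n\leq A_{4\ell+x-1}(3)$, so $\ell\geq(\alpha(n)-x)/4$.

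For the other direction, let $q=\lceil120/\varepsilon\rceil$, $n'=\lceil n/q\rceil$ and $k=\alpha(n')\leq\alpha(n)$. Theorem~\ref{thm:upper} gives a set $P$ with $n'$ hull vertices and at most $60n'$ points, which is at most $\varepsilon n$ for large $n$. Replace each hull vertex by between $1$ and $q$ nearby points, so that the new set is in general position and the $n$ replacements are its hull vertices. Any $300k$ points of $P$ have a non-vertex of $P$ in the interior of their convex hull. This remains true under small perturbations, so the new set has no $300kq$-hole.
\end{proof}

The inverse Ackermann hierarchy is known to govern a related problem, that of finding weak $\varepsilon$-nets for points in convex position. The upper bound there is due to Alon, Kaplan, Nivasch, Sharir and Smorodinsky~\cite{AKNSS}, and Bukh, Matou\v{s}ek and Nivasch~\cite{BMN} proved a superlinear lower bound for one particular polygon, the stretched diagonal. Our construction uses their stretched grid, and our lower bound has a nested structure similar to that in~\cite{AKNSS}. However, neither of our theorems is a statement about nets. Points spread uniformly around a circle have weak nets of linear size~\cite{CEGGSW}, whereas Theorem~\ref{thm:lower} applies to them too. Moreover, a net need only pierce polygons spanned by the original points, whereas the set in Theorem~\ref{thm:upper} must pierce the polygons spanned by its own points.

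\section{The lower bound}

We will not exhibit a hole directly. Instead, we look for $\ell+2$ vertices of the given polygon such that every point inside their convex hull can be cut off together with a single vertex. This suffices because of the following lemma, whose proof is the familiar argument for the Helly number of the integer lattice~\cite{B77,D73}.

\begin{lem}\label{lem:cover}
Let $Q\subset\RR^2$ be a finite set covered by open half-planes $H_1,\dots,H_\ell$. If each $H_j$ contains a point of $Q$ which lies in none of the others, then $Q$ has an $\ell$-hole.
\end{lem}

\begin{proof}
After moving the half-planes slightly, without changing their intersections with $Q$, we may assume that $H_j=\{f_j>t_j\}$ for a linear function $f_j$ which is injective on $Q$. For $j=1,\dots,\ell$ in turn, let $q_j$ minimise $f_j$ among the points of $Q$ currently covered by $H_j$ alone, and replace $H_j$ by $\{f_j\geq f_j(q_j)\}$. The half-planes only shrink, so $q_j$ always exists, and they continue to cover $Q$.

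At the end, $f_j(q_i)<f_j(q_j)$ for all $i\neq j$, so $q_1,\dots,q_\ell$ are in convex position. Any other point $q\in Q$ has $f_j(q)>f_j(q_j)$ for some $j$ and so lies outside their convex hull.
\end{proof}

For the rest of this section, let $N=2^L$ and let $x_0,x_1,\dots,x_N$ be points in convex position, labelled in order around their convex hull. For $0\leq a\leq b\leq N$, define the \emph{cap}
\[ K(a,b)=\conv\{x_a,x_{a+1},\dots,x_b\}\setminus\conv\{x_a,x_b\}. \]
If $b\geq a+2$, this is the part of the polygon lying strictly on one side of the line $x_ax_b$. Otherwise, it is empty. We will use two simple properties of caps without further comment:
\begin{enumerate}
\item $K(a',b')\subseteq K(a,b)$ whenever $a\leq a'\leq b'\leq b$;
\item $K(a,b)\cap K(a',b')=\emptyset$ whenever $b\leq a'$.
\end{enumerate}

Let $Y\subset K(0,N)$ be a finite set containing none of the $x_i$. We keep track of how each point of $Y$ appears when viewed from more and more distant vertices.

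\begin{defn}
For $0\leq\lambda\leq L$, an \emph{arc of level $\lambda$} is an interval $[a,b)\subseteq[0,N)$, where $a$ and $b$ are consecutive multiples of $2^\lambda$. We say that $y\in Y$ \emph{belongs} to this arc if $y\in K(a,b)$. The \emph{entry level} $e(y)$ is the least level of an arc to which $y$ belongs.

For $e(y)\leq\lambda\leq L$, the point $y$ belongs to a unique arc $[a,b)$ of level $\lambda$. Its \emph{position} $p_\lambda(y)$ is the largest $p$ such that $y\in K(p,b)$. Finally, $y$ is \emph{active} at level $\lambda$ if either $\lambda=e(y)$ or $e(y)<\lambda\leq L$ and $p_\lambda(y)\neq p_{\lambda-1}(y)$.
\end{defn}

In other words, $p_\lambda(y)$ records where the ray from $x_b$ through $y$ leaves the polygon.

\begin{lem}\label{lem:active}
Each position $p_\lambda(y)$ lies in every arc to which $y$ belongs, and $y$ is active at no more than $2^{e(y)}$ levels.
\end{lem}

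\begin{proof}
Let $[a,b)$ be the arc of level $e(y)$ to which $y$ belongs. It is contained in all other arcs to which $y$ belongs. If $b'\geq b$, then $y\in K(a,b')$, while $y\notin K(p,b')$ for $p\geq b$. Hence $p_\lambda(y)\in[a,b)$ for all $\lambda$. As $\lambda$ increases, the right endpoint of the arc to which $y$ belongs does not decrease, so neither does $p_\lambda(y)$. The position therefore changes at most $2^{e(y)}-1$ times.
\end{proof}

The next step is to find long ranges of levels in which almost nothing is active. We need one estimate for the Ackermann functions, in which $A_k^{(s)}$ denotes the $s$-fold iterate of $A_k$.

\begin{lem}\label{lem:ack}
If $k\geq1$, $x\geq5$ and $u+s\leq 8^x$, then $A_k^{(s)}(u)\leq A_{k+2}(x)$.
\end{lem}

\begin{proof}
Since $A_3(4)=2^{16}\geq 8^5$, an easy induction gives $A_{k+2}(x-1)\geq A_3(x-1)\geq 8^x$. Therefore,
\[ A_k^{(s)}(u)\leq A_k^{(s)}(A_{k+1}(u))=A_{k+1}(u+s)\leq A_{k+1}(A_{k+2}(x-1))=A_{k+2}(x).\qedhere \]
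\end{proof}

We say that a point is \emph{active in} a range of levels if it is active at some level in that range.

\begin{lem}\label{lem:quiet}
Let $\lambda\geq5$ be an integer with $|Y|\leq 2^{\lambda-2}N$. Then, for every $r\geq1$, there are integers $\lambda=\lambda_0<\lambda_1<\dots<\lambda_r\leq A_{4r-2}(\lambda)$ such that
\begin{enumerate}
\item $\lambda_{j+1}\geq2\lambda_j$ for $0\leq j\leq r-1$;
\item at most $4^{-\lambda_j}N$ points of $Y$ are active in $(\lambda_{j+1},\lambda_r]$ for $0\leq j\leq r-2$.
\end{enumerate}
\end{lem}

\begin{proof}
We use induction on $r$, for all admissible $\lambda$ at once. When $r=1$, take $\lambda_1=2\lambda$. Suppose that the statement holds for $r$, and set $k=4r-2$ and $m=2^{3\lambda-1}$. Note that $|Y|/m\leq 4^{-\lambda}N/2$.

Starting from $2\lambda$ and applying $A_{k+2}$ repeatedly, we obtain $m$ consecutive ranges of the form $(x,A_{k+2}(x)]$. Since $2\lambda+m\leq8^\lambda$, Lemma~\ref{lem:ack} shows that none of them extends beyond $A_{k+4}(\lambda)$. Fix one of these ranges which contains the entry levels of at most $|Y|/m$ points.

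Now start from its left endpoint $x\geq2\lambda$ and apply $A_k$ repeatedly to obtain $m2^x$ consecutive ranges of the form $(\mu,A_k(\mu)]$. Since $x+m2^x\leq8^x$, they are all contained in $(x,A_{k+2}(x)]$. By Lemma~\ref{lem:active}, a point with $e(y)\leq x$ is active in at most $2^x$ of them. We may therefore fix one of them, $(\mu,A_k(\mu)]$, in which at most $|Y|/m$ such points are active. Any other point which is active there has its entry level in $(x,A_{k+2}(x)]$. In total, at most $2|Y|/m\leq4^{-\lambda}N$ points are active in $(\mu,A_k(\mu)]$.

Finally, apply the induction hypothesis with $\mu$ in place of $\lambda$. It gives integers
\[ \mu=\lambda_1<\dots<\lambda_{r+1}\leq A_k(\mu)\leq A_{k+4}(\lambda), \]
and these, together with $\lambda_0=\lambda$, have the required properties for $r+1$.
\end{proof}

We can now choose our vertices. They will converge to a random location, with one vertex for each of the levels in Lemma~\ref{lem:quiet}. A point which cannot be cut off has to be active at a high level, which is rare. It also has to have its position in a prescribed arc of much lower level, which is unlikely.

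\begin{proof}[Proof of Theorem~\ref{thm:lower}]
We may assume that $\alpha_{4\ell+2}(n)\geq7$, since otherwise the bound is trivial. Let $\lambda=\alpha_{4\ell+2}(n)-2\geq5$, so that
\[ n>A_{4\ell+2}(\lambda+1)\geq 2^{A_{4\ell+2}(\lambda)}. \]
Let $N=2^L$ be the largest power of $2$ which is less than $n$. Then $N\geq n/2$ and $L\geq A_{4\ell+2}(\lambda)$. Let $x_0,\dots,x_N$ be consecutive vertices of a convex $n$-gon in $P$ and let $Y$ be the set of all other points of $P$ in $K(0,N)$. If $|Y|>2^{\lambda-2}N$, then $|P|>2^{\lambda-3}n\geq(\lambda+2)n/6$, as required. We therefore suppose that $|Y|\leq2^{\lambda-2}N$ and find an $\ell$-hole.

Let $\lambda_0<\dots<\lambda_{\ell+1}\leq L$ be given by Lemma~\ref{lem:quiet} with $r=\ell+1$. Choose $t\in\{0,\dots,N-1\}$ uniformly at random. Let $I_j$ be the arc of level $\lambda_j$ containing $t$ and let $v_j$ be its right endpoint, so that $t<v_0\leq v_1\leq\dots\leq v_{\ell+1}$. The probability that $v_j=v_{j+1}$ is $2^{\lambda_j-\lambda_{j+1}}\leq2^{-\lambda_j}$. Hence, the $v_j$ fail to be distinct with probability at most $2^{1-\lambda}\leq1/16$.

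For $y\in Y$ and $0\leq a<b\leq\ell+1$ with $b\geq a+3$, call the triple $(y,a,b)$ \emph{bad} if
\[ y\in K(v_a,v_b),\qquad y\notin K(v_{a+1},v_b),\qquad y\notin K(v_a,v_{b-1}). \]
Suppose that $(y,a,b)$ is bad. Then $y$ belongs to $I_b$, and the first two conditions say that $p=p_{\lambda_b}(y)$ satisfies $v_a\leq p<v_{a+1}$. In particular, $p\in I_{a+1}$.

We claim that $y$ is also active in $(\lambda_{b-1},\lambda_b]$. If not, then $e(y)\leq\lambda_{b-1}$ and $p_{\lambda_{b-1}}(y)=p$. Since $p\in I_{a+1}\subseteq I_{b-1}$, Lemma~\ref{lem:active} shows that the arc of level $\lambda_{b-1}$ to which $y$ belongs is $I_{b-1}$. But then $y\in K(p,v_{b-1})\subseteq K(v_a,v_{b-1})$, contradicting the third condition.

By Lemma~\ref{lem:quiet}, at most $4^{-\lambda_{b-2}}N$ points are active in $(\lambda_{b-1},\lambda_b]$. For each of them, the position $p_{\lambda_b}(y)$ does not depend on $t$, so it lies in $I_{a+1}$ with probability $2^{\lambda_{a+1}}/N$. The expected number of bad triples is therefore at most
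\[ \sum_{b=3}^{\ell+1}\ \sum_{a=0}^{b-3}4^{-\lambda_{b-2}}2^{\lambda_{a+1}}\leq\sum_{b=3}^{\ell+1}2^{1-\lambda_{b-2}}\leq2^{2-\lambda}\leq\frac18. \]
We may thus fix $t$ so that the $v_j$ are distinct and there are no bad triples.

Let $Q$ be the set of points of $P$ in the convex set
\[ \conv\{x_{v_0},x_{v_1},\dots,x_{v_{\ell+1}}\}\setminus\conv\{x_{v_0},x_{v_{\ell+1}}\}. \]
For $1\leq j\leq\ell$, let $H_j$ be the open half-plane which contains $x_{v_j}$ and is bounded by the line through $x_{v_{j-1}}$ and $x_{v_{j+1}}$. The point $x_{v_j}$ lies in $Q$ and in no $H_i$ with $i\neq j$. Every other point $y$ of $Q$ lies in $Y\cap K(v_0,v_{\ell+1})$. For such a point, choose $a<b$ with $y\in K(v_a,v_b)$ and $b-a$ minimal. As there are no bad triples, $b\leq a+2$, so $y\in K(v_{j-1},v_{j+1})\subset H_j$ for some $j$.

By Lemma~\ref{lem:cover}, $Q$ has an $\ell$-hole. Since $Q$ is the intersection of $P$ with a convex set, this is also a hole in $P$.
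\end{proof}

\section{The construction}

Our set will be a perturbation of a sparse subset of the stretched grid $\{(i,M^j):1\leq i,j\leq n\}$, with the diagonal $i=j$ playing the role of the polygon. We only use points with $i\leq j$, which we think of as intervals. We first describe which intervals to take, then study them combinatorially and, finally, return to the geometry.

\subsection{Scaffolds}

An \emph{interval} on a finite ordered set $S$ is a pair $z=(i,j)$ of elements of $S$ with $i\leq j$. We write $l(z)=i$ and $r(z)=j$ for its \emph{endpoints}. The following recursion is the one used by Yao~\cite{Y82} and by Alon and Schieber~\cite{AS87} for answering range queries. What is new is the property that we prove for it in the next subsection.

\begin{defn}
A family $T$ of intervals on $S$ is a \emph{$k$-scaffold} if it can be obtained by finitely many applications of the following rules:
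\begin{enumerate}
\item The \emph{complete} family of all intervals on $S$ is a $k$-scaffold for every $k\geq1$.
\item Let $k\geq2$ and let $C\subseteq S$ be a set of \emph{cuts} containing the first and last elements of $S$. A \emph{block} is a non-empty set consisting of all elements of $S$ strictly between two consecutive cuts. Then we obtain a $k$-scaffold by taking the union of
\begin{enumerate}
\item a $(k-1)$-scaffold $T_C$ on $C$,
\item a $k$-scaffold $T_B$ on each block $B$,
\item the \emph{links} $(c,p)$ and $(p,c')$ for each block $B$ and each $p\in B$, where $c<c'$ are the cuts on either side of $B$.
\end{enumerate}
\end{enumerate}
\end{defn}

By induction, a scaffold contains $(p,p)$ for every $p\in S$ and $(p,p')$ for any two consecutive elements $p<p'$ of $S$.

\begin{lem}\label{lem:size}
Let $k\geq1$ and $x\geq0$. If $1\leq|S|\leq4A_k(x)$, then there is a $k$-scaffold on $S$ with at most $(17x+3)|S|$ members.
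\end{lem}

\begin{proof}
Write $s=|S|$. We use induction on $k$ and then on $x$. If $k=1$ or $x=0$, then $s\leq8x$ or $s\leq4$, respectively, and the complete family will do. Otherwise, let $b=4A_k(x-1)\geq4$. We may assume that $s>b$, as we are otherwise done by induction on $x$.

Choose at most $s/b+2\leq3s/b$ cuts, including the two ends, so that every block has at most $b$ elements. Since $|C|\leq4A_k(x)=4A_{k-1}(b/4)$, we may take
\[ |T_C|\leq\Big(\frac{17b}{4}+3\Big)\frac{3s}{b}\leq15s. \]
There are at most $2s$ links, and the blocks contribute at most $(17(x-1)+3)s$ further intervals. The total is at most $(17x+3)s$.
\end{proof}

\subsection{Chains in scaffolds}

The next definition is the planar form of the stair-convex hull from~\cite{BMN}.

\begin{defn}
A set $Z$ of intervals \emph{surrounds} the interval $(i,j)$ if there are $w_1,w_2,w_3\in Z$ with
\[ l(w_1)<i<l(w_2),\qquad r(w_1)<j,\qquad r(w_2)<j,\qquad r(w_3)>j. \]
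We call $(w_1,w_2,w_3)$ a \emph{witness}. If $T$ is a scaffold, a set $Z\subseteq T$ is \emph{free} if it surrounds no member of $T$ and no two of its members have an endpoint in common.
\end{defn}

A sequence of intervals $z_1,\dots,z_m$ with $l(z_1)<\dots<l(z_m)$ is a \emph{rising chain} if $r(z_1)<\dots<r(z_m)$ and a \emph{falling chain} if $r(z_1)>\dots>r(z_m)$. The key point in the next lemma is that the recursion into blocks, whose depth is unbounded, costs nothing at all.

\begin{lem}\label{lem:chain}
A free rising or falling chain in a $k$-scaffold has at most $6k-2$ members.
\end{lem}

\begin{proof}
Let $Z=\{z_1,\dots,z_m\}$ be a free chain in a $k$-scaffold $T$ on $S$. First note that five members $z_1,\dots,z_5$ of a rising chain surround $(l(z_2),r(z_4))$, with witness $(z_1,z_3,z_5)$. Similarly, five members of a falling chain surround $(l(z_4),r(z_2))$, with witness $(z_3,z_5,z_1)$. Hence, a free chain in a complete family has at most four members, which settles the case $k=1$. We proceed by induction on $k$, assuming that $k\geq2$ and $m\geq8$.

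By the \emph{cells} of $T$, we mean $S$, its blocks, the blocks of these blocks and so on. Each cell $B$ carries a $k$-scaffold $T_B\subseteq T$. A cell $B\neq S$ consists of all elements of $S$ strictly between two elements $c<c'$, which we call its \emph{ends}. The scaffold $T$ then contains $(c,c')$, as well as $(c,p)$ and $(p,c')$ for all $p\in B$.

An interval is \emph{inside} a cell if both its endpoints lie in that cell, and \emph{outside} it otherwise. Fix a minimal cell $B$ with at least three members of $Z$ inside it. Let $z,z',z''$ be three such members, in the order of the chain. If $B\neq S$, let $c<c'$ be its ends. In this case,
\begin{equation}\label{eq:right}
r(w)\leq c'\quad\text{for all }w\in Z,
\end{equation}
since otherwise $(z,z'',w)$ would witness that $Z$ surrounds $(l(z'),c')\in T$.

\medskip\noindent\emph{Rising chains.} The members inside any given cell are consecutive in the chain. Suppose that there is at least one and that the cell has ends $d<d'$. Then the earlier members have left endpoint at most $d$, with equality at most once, and the later members have right endpoint at least $d'$, with equality at most once.

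If $B\neq S$, then no $w\in Z$ has $l(w)<c$, since otherwise $(w,z,z'')$ would witness that $Z$ surrounds $(c,r(z'))\in T$. Together with~\eqref{eq:right}, this shows that $z_2,\dots,z_{m-1}$ are all inside $B$, as is also the case when $B=S$. Since $m\geq8$, the scaffold $T_B$ is not complete. Let $C$ be its set of cuts.

We claim that none of $z_4,\dots,z_{m-3}$ is inside a block of $B$. Indeed, suppose that $z_t$ is inside a block with ends $d<d'$, where $4\leq t\leq m-3$. By the minimality of $B$, at most two members of $Z$ are inside this block. Hence, at least two earlier members and at least two later members are outside it. It follows that $l(z_1)<d$ and $r(z_m)>d'$, so $(z_1,z_t,z_m)$ witnesses that $Z$ surrounds $(d,d')\in T$, a contradiction.

Each of $z_4,\dots,z_{m-3}$ is therefore a link of $T_B$ or a member of $T_C$. For each of them, round the left endpoint up and the right endpoint down to the nearest element of $C$. This leaves members of $T_C$ unchanged and turns a link into $(d,d)\in T_C$, where $d$ is its endpoint in $C$.

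No interval acquires a new endpoint, so the rounded intervals still have no endpoints in common. As rounding is monotone, they form a rising chain. Moreover, if a rounded endpoint is strictly smaller, or strictly larger, than an element of $C$, then so is the original endpoint. Hence, any member of $T_C$ surrounded by the rounded chain is also surrounded by $Z$. The rounded chain is thus free in $T_C$, and $m-6\leq6(k-1)-2$ by induction.

\medskip\noindent\emph{Falling chains.} Here the intervals are nested, so the members inside any given cell form a final segment of the chain. We claim that at most three members are outside $B$. Otherwise, $B\neq S$ and $z_1,\dots,z_4$ are all outside $B$. By~\eqref{eq:right},
\[ c<r(z)<r(z_4)<r(z_3)<r(z_2)<r(z_1)\leq c', \]
so $r(z_2)$ and $r(z_4)$ lie in $B$. As $z_4$ is outside $B$, we must have $l(z_3)<l(z_4)\leq c$. But then $(z_3,z,z_1)$ witnesses that $Z$ surrounds $(c,r(z_2))\in T$, a contradiction.

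Since $m\geq8$, at least five members are inside $B$, so $T_B$ is again not complete. Let $C$ be its set of cuts. By nestedness, all members of $Z$ which are inside a block of $B$ are inside the same one, so there are at most two of them. Any member that follows a link of $T_B$ in the chain is inside a block, so $Z$ contains at most one such link. The remaining members form a free falling chain in $T_C$, and once more $m-6\leq6(k-1)-2$.
\end{proof}

\begin{lem}\label{lem:free}
A free set in a $k$-scaffold has at most $12k-3$ members.
\end{lem}

\begin{proof}
Let $Z$ be free and let $z\in Z$ be any member other than the one with the largest right endpoint. Since $Z$ does not surround $z$, the members $w$ with $r(w)<r(z)$ either all have $l(w)<l(z)$ or all have $l(w)>l(z)$. The members $z$ for which the first alternative holds form a rising chain, and those for which the second holds form a falling chain. The result now follows from Lemma~\ref{lem:chain}.
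\end{proof}

\subsection{The point set}

To deal with the rows and columns of the grid, we use Horton's construction~\cite{H83}, in the form given by Valtr~\cite{V92}. The first coordinates in a Horton set may be prescribed arbitrarily, and the second coordinates may be rescaled at will.

\begin{lem}[Horton]\label{lem:horton}
For any distinct real numbers $a_1,\dots,a_s$ and any $\delta>0$, there are $b_1,\dots,b_s\in(-\delta,\delta)$ such that the points $(a_i,b_i)$ are in general position and have no $7$-hole.
\end{lem}

In particular, any seven of these points contain a point of the set in the interior of their convex hull.

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
By Lemma~\ref{lem:size} with $x=\alpha_k(n)\geq1$, there is a $k$-scaffold $T$ on $\{1,\dots,n\}$ with $|T|\leq20n\alpha_k(n)$. Let $M=2n$ and represent $(i,j)\in T$ by the point $\phi(i,j)=(i,M^j)$. The $n$ diagonal points $\phi(i,i)$ are in convex position.

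We first check that if $(w_1,w_2,w_3)$ witnesses that $(i,j)$ is surrounded, then $\phi(i,j)$ lies in the interior of the triangle $\phi(w_1)\phi(w_2)\phi(w_3)$. The first two vertices have positive height less than $M^j$, while the third has height at least $M^{j+1}$. Hence, the horizontal line at height $M^j$ meets the side $\phi(w_1)\phi(w_3)$ at a point whose first coordinate is within $n/M<1$ of $l(w_1)$. Likewise, it meets the side $\phi(w_2)\phi(w_3)$ at a point whose first coordinate is within $n/M$ of $l(w_2)$. Since $l(w_1)\leq i-1$ and $l(w_2)\geq i+1$, the point $\phi(i,j)$ lies strictly between these two points.

We now perturb $\phi(T)$ in three steps, following the approach of Valtr~\cite{V92} and Conlon and Lim~\cite{CL} for the lattice. First, we move the points of each row vertically, so that each row becomes a set as in Lemma~\ref{lem:horton}. This keeps the columns vertical. Second, we move the points of each column horizontally, so that the same holds for each column with the coordinates exchanged. Third, we move the set into general position. We make each step so small that the diagonal stays in convex position and that any point in the interior of the convex hull of some other points stays there. Call the resulting set $P'$.

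Suppose that $Z\subseteq T$ corresponds to a hole in $P'$. Then $Z$ surrounds no member of $T$ and has at most six members in any row or column. Consequently, each element of $\{1,\dots,n\}$ is an endpoint of at most $12$ members of $Z$, and each member shares an endpoint with at most $22$ others. We can therefore greedily select a free subset of $Z$ of size at least $|Z|/23$. By Lemma~\ref{lem:free},
\[ |Z|\leq23(12k-3)<300k. \]

Finally, let $P$ be the set of points of $P'$ in the convex hull of the perturbed diagonal. Then $\conv P$ has $n$ vertices, and every hole in $P$ is also a hole in $P'$.
\end{proof}

\section{Concluding remarks}

Call $S\subset\RR^2$ \emph{discrete} if every bounded set contains finitely many of its points. The \emph{quantitative Helly number} $c(S,k)$ is the least $c$ with the following property: whenever the intersection of a finite family of convex sets contains exactly $k$ points of $S$, some subfamily of at most $c$ sets already has an intersection containing exactly $k$ points of $S$. The ordinary Helly number $c(S,0)$ is the size of the largest hole in $S$.

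Averkov, Gonz\'alez Merino, Paschke, Schymura and Weltge~\cite{AGPSW} showed that $c(S,k)$ is at most the largest number of vertices of a polygon which has its vertices in $S$ and contains at most $k$ further points of $S$. They also gave a bound on $c(S,k)$ which is linear in $k$ whenever $c(S,0)$ is finite. Sublinear bounds are known for the integer lattice~\cite{AGPSW,CHZ}, where they come from the geometry of numbers. By Theorem~\ref{thm:lower}, if $S$ has no $\ell$-hole, then such a polygon with $n$ vertices satisfies $n+k\geq n\alpha_{4\ell+2}(n)/6$. Hence, in the plane, no arithmetic structure is needed.

\begin{cor}
If $S\subset\RR^2$ is discrete and has finite Helly number, then $c(S,k)=o(k)$.
\end{cor}

Our results have two clear limitations. The first is that Theorem~\ref{thm:upper} fixes one particular convex $n$-gon, whereas Theorem~\ref{thm:lower} applies to all of them. We do not know whether every convex $n$-gon, or even the regular one, can be fixed with $n^{1+o(1)}$ points. Nor do we know whether an arbitrary set of $n$ points in general position can be fixed with polynomially many.

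The second is that our arguments are planar. In particular, they say nothing about what remains the central problem in the area, that of determining how the size of the largest unavoidable hole grows with the dimension (see~\cite{BCH}). We suspect, however, that Theorem~\ref{thm:lower} has an analogue in every dimension: a convex polytope in $\RR^d$ with $n$ vertices and $O(n)$ further points inside it should span a hole whose size tends to infinity with $n$.

\end{document}
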